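\documentclass[10pt,leqno]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\pf}{pf}
\DeclareMathOperator{\diag}{diag}
\newcommand{\av}{\mathbb{E}}

\title[Hopf's conjecture for Einstein six-manifolds]{Hopf's Sign Conjecture for
Nonnegatively Curved Einstein Six-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C25; Secondary 53C20, 53C21}
\keywords{Hopf conjecture, Euler characteristic, Einstein manifolds,
Gauss--Bonnet integrand, Weitzenb\"ock operator}

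\begin{document}
\begin{abstract}
We prove that a closed Einstein six-manifold with nonnegative sectional
curvature has nonnegative Euler characteristic. In particular, $S^6$ and
$S^3\times S^3$ are the only closed two-connected six-manifolds that carry such
a metric. The Gauss--Bonnet integrand can be negative in this dimension, and we
determine by how much: every six-dimensional curvature tensor with nonnegative
sectional curvature satisfies the sharp inequality
$\Pf(R)\geq-\frac19\sqrt{\det\Ric}$. The proof combines a formula for the
integrand in terms of the Weitzenb\"ock operator on three-forms with an
expansion at a three-plane of least mixed scalar curvature.
\end{abstract}
\maketitle

\section{Introduction}

Hopf's sign conjecture predicts that a closed even-dimensional manifold with
$\sec\geq0$ has Euler characteristic $\chi\geq0$. In dimension four the
Gauss--Bonnet integrand is itself nonnegative, by an argument of Milnor
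\cite{Chern}. Geroch \cite{Geroch} showed that this fails in dimension six; see
also \cite{Klembeck}. Positive results in higher dimensions have been obtained
under pinching \cite{BK} or symmetry \cite{PS,KWW} assumptions. The strict form
of the conjecture, that $\sec>0$ implies $\chi>0$, was recently disproved by
Guo--Fang--Lu \cite{GFL}, who found positively curved metrics on
$S^3\times S^3$; see also \cite{DHL,Wulle}. These counterexamples have $\chi=0$,
and to our knowledge the inequality $\chi\geq0$ is still open in dimension six.

We prove this inequality for Einstein metrics. The Gauss--Bonnet formula for
Einstein six-manifolds was studied by Sakai \cite{Sakai} and Kr\"oncke
\cite{Kroencke}. Unlike its four-dimensional counterpart, it contains terms that
are cubic in the Weyl tensor and have no sign.

\begin{theorem}\label{thm:main}
Let $(M^6,g)$ be a closed Einstein manifold with nonnegative sectional
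curvature. Then $\chi(M)\geq0$.
\end{theorem}

\begin{corollary}\label{cor:two-connected}
A closed two-connected six-manifold admits an Einstein metric with nonnegative
sectional curvature if and only if it is diffeomorphic to $S^6$ or
$S^3\times S^3$.
\end{corollary}

\begin{remark*}
The product $S^3\times S^3$ shows that Theorem~\ref{thm:main} is sharp. A
positive Einstein constant alone does not suffice: the Fermat cubic threefold
carries a positive K\"ahler--Einstein metric \cite{Tian} and has $\chi=-6$.
\end{remark*}

The theorem rests on a pointwise estimate that does not require the Einstein
condition. We normalize the Gauss--Bonnet integrand by
\begin{equation}\label{eq:GB}
8\pi^3\chi(M)=\int_M\Pf(R)\,dV_g,
\end{equation}
so that it equals $15$ on the unit sphere. Let $R_*$ be the curvature tensor on
$\mathbb R^3\oplus\mathbb R^3$ given by
\[
R_*(x,x',x,x')=\tfrac52\,|a\times a'+b\times b'|^2,
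\qquad x=(a,b),\quad x'=(a',b').
\]
This is a sum of squares of the kind used in \cite{Geroch,Klembeck}. It has
$\sec\geq0$, $\Ric=5g$ and $\Pf(R_*)=-\frac{125}9$. We show that no example is
worse.

\begin{theorem}\label{thm:algebraic}
Every algebraic curvature tensor on $\mathbb R^6$ with $\sec\geq0$ satisfies
\[
\Pf(R)\geq-\tfrac19\sqrt{\det\Ric}.
\]
If $\Ric=5g$, then equality holds exactly when $R$ is isometric to $R_*$.
\end{theorem}

For an Einstein metric, Bishop's volume bound turns this into
$\chi\geq-\frac{50}{27}$. The Euler characteristic of a closed oriented
six-manifold is even, and Theorem~\ref{thm:main} follows. There is little room
here, since the constant $\frac18$ in place of $\frac19$ would give nothing.

The proof of Theorem~\ref{thm:algebraic} reduces to $\Ric=5g$ and then uses two
complementary representations of $\Pf(R)$. For a three-plane $A$, choose
orthonormal bases $e_i$ of $A$ and $f_\alpha$ of $A^\perp$, and define the
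\emph{mixed scalar curvature} and its minimum by
\[
\sigma(A)=\sum_{i,\alpha}\sec(e_i,f_\alpha),\qquad
\sigma_{\min}=\min_A\sigma(A).
\]
The first representation writes $\Pf(R)$ in terms of the Jacobi operators and
the Weitzenb\"ock operator on three-forms. It loses too much near $R_*$, but it
is effective when $\sigma_{\min}$ is not small.

\begin{proposition}[Spectral estimate]\label{prop:far}
If $\sec\geq0$, $\Ric=5g$ and $\sigma_{\min}\geq\frac94$, then
$\Pf(R)>-\frac{125}9$.
\end{proposition}

The second representation expands $\Pf(R)$ along a splitting $A\oplus A^\perp$
that realizes $\sigma_{\min}$. Its indefinite terms involve several blocks of
$R$ that cannot all be large at once, and we estimate them jointly.

\begin{proposition}[Sharp block estimate]\label{prop:near}
If $\sec\geq0$, $\Ric=5g$ and $\sigma_{\min}\leq\frac94$, then
$\Pf(R)\geq-\frac{125}9$, with equality exactly when $R$ is isometric to $R_*$.
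\end{proposition}

The same estimates apply to metrics that are almost Einstein. They also give
the strict sign, in positive and in negative curvature, under a mild pinching
assumption.

\begin{corollary}\label{cor:pinched}
Let $(M^6,g)$ be a closed Riemannian manifold.
\begin{enumerate}
\item If $\sec\geq0$, $\Ric\geq5g$ and $\scal\leq\frac{123}4$, then
$\chi(M)\geq0$.
\item If $\Ric=\rho g$ with $\rho\neq0$ and $\sec/\rho\geq\frac1{25}$, then
$\rho\,\chi(M)>0$.
\end{enumerate}
\end{corollary}

Without this pinching, we do not decide whether an Einstein six-manifold with
$\sec>0$ has $\chi>0$, or whether one with $\sec\leq0$ has $\chi\leq0$.

Section~\ref{sec:prelim} fixes conventions and derives the first
representation. Propositions~\ref{prop:far} and \ref{prop:near} are proved in
Sections~\ref{sec:far} and \ref{sec:near}, respectively.
Section~\ref{sec:proofs} deduces the theorems and their corollaries.

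\section{Preliminaries}\label{sec:prelim}

\subsection{Curvature tensors and the Pfaffian}

Let $V=\mathbb R^6$. We regard an algebraic curvature tensor $R$ as a symmetric
bilinear form on $\bigwedge^2V$, with $\sec(x,y)=R(x\wedge y,x\wedge y)$ for
orthonormal $x,y$. The tensor of constant curvature one is $I$. Matrices carry
the Hilbert--Schmidt inner product, and $\av$ denotes the average over the unit
vectors that appear in an expression. The integrand in \eqref{eq:GB} is
\[
\Pf(R)=\frac1{384}\sum_{\pi,\tau\in S_6}\operatorname{sgn}(\pi\tau)\,
R_{\pi_1\pi_2\tau_1\tau_2}R_{\pi_3\pi_4\tau_3\tau_4}R_{\pi_5\pi_6\tau_5\tau_6}.
\]
It is invariant under $SL(6,\mathbb R)$. Let $\pf(\omega)$ be the ordinary
Pfaffian of a two-vector. Then $\Pf(R)$ is obtained from
$\pf(\omega)\pf(\omega')$ by the following \emph{pairing rule}: in each
monomial, match the three coordinates of $\omega$ with those of $\omega'$ in all
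six ways, and replace each matched pair by the corresponding entry of $R$.

Until Section~\ref{sec:proofs} we assume $\sec\geq0$ and $\Ric=5g$. Thus
$R=I+W$, where $W$ is a Weyl tensor.

\subsection{Two elementary inequalities}

The first is a form of Schur's inequality; compare \cite{CLR}.

\begin{lemma}\label{lem:schur}
The power sums $p_k=\sum_ix_i^k$ of nonnegative numbers satisfy
$6p_3-5p_1p_2+p_1^3\geq0$.
\end{lemma}

\begin{proof}
Fix $p_1>0$ and choose a minimizer with the fewest nonzero entries. When two
entries vary with fixed sum, the expression is affine in their product. Hence
all nonzero entries are equal. For $k$ entries equal to one, the value is
$k(k-2)(k-3)\geq0$.
\end{proof}

The second is Berger's estimate \cite{Berger}. For an orthonormal four-frame,
add the curvatures of $(e_1\pm e_3)\wedge(e_2\pm e_4)$ and
$(e_1\pm e_4)\wedge(e_2\mp e_3)$, and do the same with $-e_4$ in place of $e_4$.
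The Bianchi identity gives
\begin{equation}\label{eq:berger}
6|R_{1234}|\leq2(R_{1212}+R_{3434})+R_{1313}+R_{1414}+R_{2323}+R_{2424}.
\end{equation}
For an orthonormal basis $e_1,e_2,e_3,f_1,f_2,f_3$ and a cyclic permutation
$(i,j,k)$ of $(1,2,3)$, put
\begin{gather*}
u_k=\sec(e_i,e_j)+\sec(f_i,f_j),\qquad v_k=\sec(e_i,f_j)+\sec(e_j,f_i),\\
\kappa_k=\sec(e_k,f_k).
\end{gather*}
The Einstein condition implies
\begin{equation}\label{eq:frame}
u_k+v_k+\kappa_i+\kappa_j=5+\kappa_k.
\end{equation}

\subsection{Three-forms}

The Hodge star makes $\bigwedge^3V$ a Hermitian space of complex dimension ten.
As a representation of $\operatorname{Spin}(6)=SU(4)$ it is $S^2\mathbb C^4$.
The Weitzenb\"ock curvature operator $\mathcal W$ of $R$ on three-forms is
Hermitian on this space, and
\[
\mathcal W=9\Id+H,
\]
where $H$ depends linearly on $W$. Traces and norms on this space are taken
over $\mathbb C$. We use two standard matrix entries of $\mathcal W$ with
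respect to the real inner product. If $\xi$ is a unit volume form of $A$, then
$\langle\mathcal W\xi,\xi\rangle=\sigma(A)$. For an orthonormal five-frame, the
entry between $e_1\wedge e_2\wedge e_5$ and $e_3\wedge e_4\wedge e_5$ is
$-2R_{1234}$.

For a Hermitian matrix $X$ on $\mathbb C^4$, let
$\widehat X=\frac12(X\otimes\Id+\Id\otimes X)$, acting on $S^2\mathbb C^4$.
Weyl tensors form an irreducible representation of dimension $84$, while the
matrices $X$ form a representation of dimension $16$. By Schur's lemma,
\begin{equation}\label{eq:partial-trace}
\tr(H\widehat X)=0.
\end{equation}
In particular, $\tr H=0$.

We also need the classical normal form for three-forms in dimension six. Normal
forms were used to estimate $\mathcal W$ in this degree and dimension by Seaman
\cite{Seaman} and Wink \cite{Wink}.

\begin{lemma}\label{lem:normal}
Let $\phi$ be a unit three-form. After multiplying $\phi$ by a unit complex
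number, there are a unitary basis $z_0,\dots,z_3$ of $\mathbb C^4$ and an
orthonormal basis $e_k,f_k$ of $V$ such that
\[
\phi=\sum_\alpha d_\alpha z_\alpha^2,\quad d_\alpha\geq0,\qquad
\xi_0:=e_1\wedge e_2\wedge e_3=\tfrac12\sum_\alpha z_\alpha^2.
\]
Moreover, $\phi$ is a real linear combination of $\xi_0$ and the three forms
$\xi_k=e_k\wedge f_i\wedge f_j$.
\end{lemma}

\begin{proof}
Start with any orthonormal basis. The four forms
$\bigwedge_k(e_k+\sqrt{-1}\,s_kf_k)/\sqrt2$, with signs satisfying
$s_1s_2s_3=1$, are the extremal weight vectors of one eigenspace of the Hodge
star. They therefore correspond to the squares of a unitary basis. Expansion
gives the formula for $\xi_0$ and
$\xi_k=\pm\frac12(z_0^2+z_k^2-z_i^2-z_j^2)$. By Takagi's factorization of complex
symmetric matrices, an element of $U(4)=U(1)\cdot SU(4)$ moves $\phi$ into the
stated form.
\end{proof}

\subsection{A spectral representation of the integrand}

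For a unit vector $v$, let $J_v=\Id+j_v$ be the Jacobi operator of $R$ on
$v^\perp$. Then $J_v\geq0$ and $\tr j_v=0$. Set $h_k=\tr H^k$.

\begin{lemma}\label{lem:representation}
For every Weyl tensor $W$ on $\mathbb R^6$,
\begin{equation}\label{eq:representation}
\av\tr j_v^2=\frac{h_2}{32},\qquad
26\Pf(I+W)=390+\frac{13}4h_2+h_3+160\,\av\tr j_v^3.
\end{equation}
\end{lemma}

\begin{proof}
The spaces of $O(6)$-invariant homogeneous polynomials of degrees one, two and
three on Weyl tensors have dimensions zero, one and two \cite{FKWC}. It
therefore suffices to check the identities, degree by degree, on the Einstein
products $S^3\times S^3$ and $S^2\times S^2\times S^2$.

The eigenvalues of $H$ are read off from the coordinate three-planes. The
Jacobi eigenvalues are $\frac52(t_1,t_1,t_2,t_2,0)$ and $5(t_1,t_2,t_3,0,0)$,
where $t_i$ is the squared length of the component of $v$ in the $i$th factor.
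The moments $(\av t_i^2,\av t_i^3)$ are $(\frac5{16},\frac7{32})$ and
$(\frac16,\frac1{10})$, respectively. With multiplicities in brackets, we obtain
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c|c|c|c|c|c}
 & \Pf(I+sW) & H & h_2 & h_3 & \av\tr j_v^2 & \av\tr j_v^3\\ \hline
(S^3)^2 & 15+\frac{45}4s^2-\frac{105}4s^3 & -9,\ 1^{[9]} & 90 & -720 &
\frac{45}{16} & \frac{15}{64}\\
(S^2)^3 & 15+30s^2+80s^3 & 6^{[4]},\ (-4)^{[6]} & 240 & 480 & \frac{15}2 & 10
\end{array}
\]
The two vectors $(h_3,\av\tr j_v^3)$ are linearly independent, and both rows
satisfy \eqref{eq:representation} in each degree.
\end{proof}

Averaging $\tr(J_vj_v^2)\geq0$ gives $\av\tr j_v^3\geq-\av\tr j_v^2$. Averaging
Lemma~\ref{lem:schur} for the eigenvalues of $J_v$ gives
$\av\tr j_v^3\geq\frac76\av\tr j_v^2-5$. Hence
\begin{align}
26\Pf(R)&\geq390-\tfrac74h_2+h_3,\label{eq:small}\\
26\Pf(R)&\geq-410+\tr f(H),\label{eq:large}
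\end{align}
where $f(x)=x^2(x+\theta)$ and $\theta=\frac{109}{12}$.

\section{The spectral estimate}\label{sec:far}

Throughout this section $\sigma_{\min}\geq\frac94$. Only eigenvalues of $H$
below $-\theta$ contribute negatively to $\tr f(H)$. We first bound the lowest
eigenvalue $-\mu$, and then show that the positive part $H_+$ compensates for
it. Let $\phi$ be a unit eigenvector for $-\mu$, in the normal form of
Lemma~\ref{lem:normal}.

\subsection{The lowest eigenvalue}

\begin{lemma}\label{lem:lowest}
We have $\mu\leq\frac{23}2$.
\end{lemma}

\begin{proof}
Define a symmetric $4\times4$ matrix $C$ by
\begin{align*}
C_{00}&=v_1+v_2+v_3+\kappa_1+\kappa_2+\kappa_3,&
C_{0k}&=-\tfrac13(2u_k+v_k+\kappa_i+\kappa_j),\\
C_{kk}&=u_i+u_j+v_k+\kappa_1+\kappa_2+\kappa_3,&
C_{ij}&=-\tfrac13(u_k+2v_k+\kappa_i+\kappa_j).
\end{align*}
The diagonal entries are the mixed scalar curvatures
$\langle\mathcal W\xi_\alpha,\xi_\alpha\rangle$, so they exceed $2$. By
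\eqref{eq:berger},
$|\langle\mathcal W\xi_\alpha,\xi_\beta\rangle|\leq-C_{\alpha\beta}$ for
$\alpha\neq\beta$. Thus $9-\mu\geq\langle Ca,a\rangle$ for the unit vector with
entries $a_\alpha=|\langle\phi,\xi_\alpha\rangle|$.

Fix $a$, and regard $\ell=\langle Ca,a\rangle+\frac52$ as an affine function on
the polytope of nonnegative solutions $(u,v,\kappa)$ of \eqref{eq:frame}. We must
show that $\ell\geq0$ wherever all $C_{\alpha\alpha}\geq2$. Associate $u_k$ with
the pair $\{0,k\}$, $v_k$ with $\{i,j\}$, and $\kappa_k$ with the partition into
these pairs. The construction is then equivariant under permutations of
$\{0,1,2,3\}$. A vertex has at most three nonzero coordinates. Up to
permutations, the vertices have the following nonzero coordinates:
\begin{align*}
&\text{(a) } u_1=u_2=u_3=5, &&\text{(b) } v_1=u_2=u_3=5,\\
&\text{(c) } \kappa_1=5,\ u_1=10, &&\text{(d) } \kappa_1=\kappa_2=\kappa_3=5.
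\end{align*}
At (d) the matrix $C$ is diagonally dominant, so $C\geq0$.

Use $(v,\kappa)$ as affine coordinates with origin at (a). Along the axes
$v_1=s$ and $\kappa_1=s$, the matrix $3C$ equals, respectively,
\[
\left(\begin{smallmatrix}
3s&s-10&-10&-10\\ s-10&30+3s&-5&-5\\ -10&-5&30-3s&-5-s\\ -10&-5&-5-s&30-3s
\end{smallmatrix}\right),\qquad
\left(\begin{smallmatrix}
3s&-10-2s&s-10&s-10\\ -10-2s&30-3s&-5&-5\\ s-10&-5&30+3s&-5-s\\
s-10&-5&-5-s&30+3s
\end{smallmatrix}\right).
\]
These axes reach (b) and (c) at $s=5$. A symmetric matrix with nonpositive
off-diagonal entries is positive semidefinite if it maps a vector with positive
entries to one with nonnegative entries. The following vectors show in this way
that $3C+\frac{15}2\Id\geq0$ at $s=2$ and $s=5$:
\[
\begin{array}{c|cc}
 & s=2 & s=5\\ \hline
v_1=s & (10,3,5,5) & (10,3,10,10)\\
\kappa_1=s & (16,9,5,5) & (4,4,1,1)
\end{array}
\]

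If $\ell\geq0$ at every vertex of type (a), then $\ell\geq0$ at all vertices
and we are done. Otherwise we may assume that its value $\ell_0$ at the origin
is negative. Since $\ell\geq0$ at $s=2$ on each of the six axes, and $C_{00}$ is
the sum of the six coordinates,
\[
\ell\geq\ell_0\bigl(1-\tfrac12C_{00}\bigr)\geq0.\qedhere
\]
\end{proof}

\subsection{The positive part}

\begin{lemma}\label{lem:positive}
We have $|H_+|\geq\mu-5.7$.
\end{lemma}

\begin{proof}
Put $D=\diag(d_0,\dots,d_3)$, $p=\sum d_\alpha^3$,
$c=\langle\phi,\xi_0\rangle=\frac12\sum d_\alpha$ and $t=c^2\leq1$. Since
$\sum d_\alpha^2=1$, Cauchy--Schwarz and Lemma~\ref{lem:schur} give
\begin{equation}\label{eq:p}
p\geq\frac1{2c},\qquad p\geq\frac{c(5-4t)}3.
\end{equation}
Let $\Pi$ be the orthogonal projection onto $\phi^\perp$. For $s\in\{0,1\}$
consider the positive semidefinite operator $\Theta=\widehat D+s\,\xi_0\xi_0^*$.
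By \eqref{eq:partial-trace} and $\sigma_{\min}\geq\frac94$,
\[
-\tfrac{27}4s\leq\tr(H\Theta)\leq|H_+|\,|\Pi\Theta\Pi|-\mu(p+st).
\]
We have $|\widehat D|^2=t+\frac32$, $\langle\widehat D\phi,\phi\rangle=p$ and
$\widehat D\xi_0=\frac12\phi$. Therefore
\[
|\Pi\Theta\Pi|^2\leq t+\tfrac32-p^2+s(2tp-c)+s^2(1-t)^2.
\]

\smallskip\noindent\emph{The case $t\leq\frac58$.} Using the first bound in
\eqref{eq:p} for $t\leq\frac12$ and the second otherwise, we get
$p^2\geq\frac{125}{288}$. The choice $s=0$ then gives
$|H_+|^2\geq\frac{125}{487}\mu^2$. By Lemma~\ref{lem:lowest},
$|H_+|\geq0.506\,\mu\geq\mu-5.7$.

\smallskip\noindent\emph{The case $t\geq\frac58$.} Here
$p+t\geq1.075+\frac t3$. Indeed, on $[\frac58,\frac34]$ the second bound in
\eqref{eq:p} is concave in $t$, so it suffices to check the endpoints. On
$[\frac34,1]$ the function $\frac1{2c}+t$ has slope greater than $\frac13$.
For $s=1$ we have
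\[
|\Pi\Theta\Pi|^2\leq n(t):=\tfrac52-t+2t^2-\sqrt t.
\]
On $[\frac58,1]$ this function satisfies $n\geq1.86$, $0<n'\leq\frac52$ and
$n''\geq4$, so $\sqrt n$ is convex. Its values at the endpoints are less than
$1.37$ and $1.59$. Consequently,
\[
11.5\,(p+t)-6.75\geq11.5\bigl(1.075+\tfrac t3\bigr)-6.75\geq5.8\sqrt n.
\]
Since $6.75/\sqrt n\leq5$ and $\mu\leq11.5$, it follows that
\[
|H_+|\geq\frac{\mu(p+t)-6.75}{\sqrt n}
\geq5.8-\Bigl(1-\frac\mu{11.5}\Bigr)\Bigl(5.8+\frac{6.75}{\sqrt n}\Bigr)
\geq\mu-5.7.\qedhere
\]
\end{proof}

\subsection{Proof of the spectral estimate}

\begin{proof}[Proof of Proposition~\ref{prop:far}]
If $h_2\leq64$, then $|h_3|\leq512$ and \eqref{eq:small} gives $\Pf(R)\geq-9$.
Assume $h_2\geq64$. By \eqref{eq:large}, it is enough to show that
$\tr f(H)\geq50$, since $-\frac{360}{26}>-\frac{125}9$. We count the eigenvalues
of $H$ below $-\theta$.

\smallskip\noindent\emph{No such eigenvalue.} As $\tr H=0$ and $H_+$ has rank at
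most nine, $h_2\leq|H_+|^2+(\tr H_+)^2\leq10|H_+|^2$. Hence
$\tr f(H)\geq\theta|H_+|^2>58$.

\smallskip\noindent\emph{Exactly one.} Since $\tr H_+^3\geq\frac13|H_+|^3$,
Lemma~\ref{lem:positive} gives
\[
\tr f(H)\geq\theta(\mu-5.7)^2+\tfrac13(\mu-5.7)^3-\mu^2(\mu-\theta).
\]
The right side is concave for $\theta\leq\mu\leq\frac{23}2$. Its values at the
endpoints exceed $116$ and $50.9$.

\smallskip\noindent\emph{At least two.} The polynomial
$q(x)=(x-\frac52)^2(x+\theta+5)$ differs from $f$ by an affine function. Thus
$\tr f(H)=\tr q(H)-10q(0)$, where $10q(0)<881$. On $[-\frac{23}2,\infty)$ we have
$q\geq0$. On $[-\frac{23}2,-\theta]$ the function $q$ is log-concave, and it
exceeds $506$ at both endpoints. Hence $\tr f(H)>131$.
\end{proof}

\section{A sharp block estimate}\label{sec:near}

Let $A$ minimize $\sigma$, put $B=A^\perp$, and write
$\sigma(A)=9m$, where $0\leq m\leq\frac14$. Orient $A$ and $B$. Latin indices
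refer to an oriented orthonormal basis $e_i$ of $A$, and Greek indices to one
$f_\alpha$ of $B$. Repeated indices in tensor contractions are summed, and
$\varepsilon$ is the Levi-Civita symbol.

\subsection{The block decomposition}

For $a,a',a''\in A$ and $b,b',b''\in B$, define the blocks of $R$ by
\begin{align*}
R(a\wedge a',a\wedge a')&=P(a\times a',a\times a'),\\
R(b\wedge b',b\wedge b')&=Q(b\times b',b\times b'),\\
R(a\wedge a',b\wedge b')&=E(a\times a',b\times b'),\\
R(a\wedge b,a'\wedge b')&=K(a,a';b,b')+\tfrac12E(a\times a',b\times b'),\\
R(a'\wedge a'',a\wedge b)&=\langle S_b(a'\times a''),a\rangle,\\
R(b'\wedge b'',a\wedge b)&=\langle T_a(b'\times b''),b\rangle.
\end{align*}
Here $P$ and $Q$ are symmetric. By the Bianchi identity, $K$ is symmetric in
each pair of arguments, and $S_b$ and $T_a$ are trace-free. We have
$K(a,a;b,b)\geq0$. Write $K(X,X')=K_{ij\alpha\beta}X_{ij}X'_{\alpha\beta}$, and
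let $K_A\geq0$ and $K_B\geq0$ be the partial traces of $K$, acting on $A$ and
$B$. Each has trace $9m$.

The Einstein condition gives $\sigma(A)=15-2\tr P$ and
\begin{equation}\label{eq:PQ}
P=\lambda\Id+K_A,\qquad Q=\lambda\Id+K_B,\qquad
\lambda=\tfrac52-\tfrac92m\geq\tfrac{11}8.
\end{equation}
In particular, $A$ maximizes $\tr P$. The first variation yields
$\sum_iR(e_i,a,e_i,b)=0$, which says that each $S_b$ is symmetric. The same
holds for $T_a$. Let $\eta$ be the larger of the norms of the trace-free parts
of $K_A$ and $K_B$.

\begin{lemma}\label{lem:blocks}
We have $\Pf(R)=K(P,Q)+\Delta(K)+F_1+F_2$, where
\begin{align*}
\Delta(K)&=\tfrac16\varepsilon_{ijk}\varepsilon_{i'j'k'}
\varepsilon_{\alpha\beta\gamma}\varepsilon_{\alpha'\beta'\gamma'}
K_{ii'\alpha\alpha'}K_{jj'\beta\beta'}K_{kk'\gamma\gamma'},\\
F_1&=\tfrac32K_{ij\alpha\beta}E_{i\alpha}E_{j\beta}-3\det E,\\
F_2&=Q_{\alpha\beta}\langle S_\alpha,S_\beta\rangle
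+P_{ij}\langle T_i,T_j\rangle+3Y-2Z,
\end{align*}
and
\[
Y=E_{j\alpha}(S_\beta)_{ij}(T_i)_{\alpha\beta},\qquad
Z=\varepsilon_{jkl}\varepsilon_{\beta\gamma\delta}
(S_\beta)_{ij}K_{ik\alpha\gamma}(T_l)_{\alpha\delta}.
\]
\end{lemma}

\begin{proof}
Using cross products, write a two-vector as
$\omega=(x,X,y)\in A\oplus(A\otimes B)\oplus B$. Then
$\pf(\omega)=x^TXy-\det X$. We apply the pairing rule, noting that $X_{i\alpha}$
and $X_{j\beta}$ pair to
$K_{ij\alpha\beta}+\frac12\varepsilon_{ijk}\varepsilon_{\alpha\beta\gamma}E_{k\gamma}$.
Abbreviate $L=K_{ij\alpha\beta}E_{i\alpha}E_{j\beta}$.

The six pairings of $x^TXy$ with itself give
\[
K(P,Q)+(L-3\det E)+Q_{\alpha\beta}\langle S_\alpha,S_\beta\rangle
+P_{ij}\langle T_i,T_j\rangle+2Y.
\]
The two cross terms give $-2Z+Y$. For the second summand we use
$\varepsilon_{jkl}\varepsilon_{ikp}=\delta_{ji}\delta_{lp}-\delta_{jp}\delta_{li}$
and the vanishing traces of $S_b$ and $T_a$.

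In the pairing of $\det X$ with itself, the terms of odd degree in $E$ change
sign when the two triples of Latin indices are interchanged, so they vanish.
The identity
$\varepsilon_{ijk}\varepsilon_{i'j'k'}\varepsilon_{jj'p}\varepsilon_{kk'r}
=\delta_{ip}\delta_{i'r}+\delta_{ir}\delta_{i'p}$
shows that the remaining terms are $\Delta(K)+\frac12L$.
\end{proof}

\subsection{The terms independent of $S$ and $T$}

The quantity $\Delta(K)$ is a double mixed discriminant in the sense of Finski
\cite{Finski}. Its nonnegativity for $3\times3$ matrices is due to Wan
\cite{Wan}. We include a proof in our setting.

\begin{lemma}\label{lem:main-terms}
We have $\Delta(K)\geq0$ and $K(P,Q)\geq9m(\lambda+3m)^2+\lambda\eta^2$.
\end{lemma}

\begin{proof}
For the first claim we may assume, by approximation, that $K(a,a;b,b)>0$ for
$a,b\neq0$. Minimize $K(X,X')$ over positive definite matrices of determinant
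one. This shows that, after unimodular changes of basis and a rescaling, we may
assume $K_A=K_B=\Id$. These operations preserve the sign of $\Delta$.

Let $\mathcal D$ be the symmetric trilinear form with $\mathcal D(X,X,X)=6\det X$,
and regard each $K_{ij}$ as a matrix on $B$. Put
$D_2=\mathcal D(\Id,K_{ij},K_{ij})$ and $D_3=\mathcal D(K_{ij},K_{jk},K_{ki})$, so
that $6\Delta=6-3D_2+2D_3$. For unit $a$, the matrix $K_{ij}a_ia_j$ is positive
semidefinite with trace one. Let $s_2,s_3$ be the elementary symmetric
functions of its eigenvalues. The moments of the two-sphere give
\[
30\,\av s_2=6+2D_2,\qquad 630\,\av s_3=6+6D_2+8D_3.
\]
Lemma~\ref{lem:schur} says that $9s_3\geq4s_2-1$. Hence
\[
24\Delta=\av(630s_3-270s_2+72)\geq\av(10s_2+2)>0.
\]

For the second claim, assume $m>0$ and use eigenbases of $K_A$ and $K_B$, with
eigenvalues $r_i$ and $r'_\alpha$. These are the row and column sums of the
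nonnegative matrix $k_{i\alpha}=\sec(e_i,f_\alpha)$. Summing over its nonzero
entries, H\"older's inequality gives the estimate of \cite{AWM}:
\[
(9m)^3\leq\Bigl(\sum k_{i\alpha}r_ir'_\alpha\Bigr)
\Bigl(\sum\frac{k_{i\alpha}}{r_i}\Bigr)
\Bigl(\sum\frac{k_{i\alpha}}{r'_\alpha}\Bigr)\leq9K(K_A,K_B).
\]
By \eqref{eq:PQ}, $K(P,Q)\geq9m\lambda^2+\lambda(54m^2+\eta^2)+81m^3$, as
claimed.
\end{proof}

\begin{lemma}\label{lem:F1}
We have $F_1\geq-\frac{125}9+13m$.
\end{lemma}

\begin{proof}
Choose the oriented bases so that $E=\diag(x_1,x_2,x_3)$, with all $x_k\geq0$ or
all $x_k\leq0$. In this proof only the indicated sums are taken, and they run
over the cyclic permutations $(i,j,k)$. Put $n_k=K(e_i,e_j;f_i,f_j)$ and
$\nu=\sum v_k$, so that $\nu+\sum\kappa_k=9m$.

Evaluate $K$ on the two pairs $(\tau e_i\pm e_j,\tau f_i\pm f_j)$ and add, then
do the same with $-f_j$ in place of $f_j$. Optimizing over $\tau$ gives
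$|n_k|\leq\frac14v_k+\frac12\sqrt{\kappa_i\kappa_j}$. Thus
\[
\zeta_k:=n_k+\tfrac14v_k+\tfrac12\sqrt{\kappa_i\kappa_j}\geq\max\{0,2n_k\}.
\]
Since $\sum\kappa_kx_k^2\geq\sum\sqrt{\kappa_i\kappa_j}\,x_ix_j$,
\begin{align}
-F_1&=3x_1x_2x_3-\tfrac32\sum\kappa_kx_k^2-3\sum n_kx_ix_j\notag\\
&\leq3\Bigl(x_1x_2x_3-\sum\zeta_kx_ix_j\Bigr)+\tfrac34\sum v_kx_ix_j.
\label{eq:F1}
\end{align}

Now vary $A$ through the spans of $\cos\tau\,e_k+\sin\tau\,f_k$. The coefficient
of $\tau^2$ in the curvature of the plane with indices $i,j$ is
$-2\sec(e_i,e_j)+3x_k+v_k-2n_k$. As $A$ maximizes $\tr P$,
\begin{equation}\label{eq:second-variation}
3\sum x_k\leq15-9m-\nu+2\sum n_k.
\end{equation}
Hence $\sum(x_k-\zeta_k)\leq5-3m-\frac\nu3$. The bracket in \eqref{eq:F1} is
nonpositive unless $x_k>\zeta_k$ for all $k$. In that case it is at most
$\prod(x_k-\zeta_k)$. So it never exceeds $(\frac53-m-\frac\nu9)^3$.

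By \eqref{eq:berger} and \eqref{eq:frame},
$6|x_k|\leq10+2\kappa_k-\kappa_i-\kappa_j$. It follows that
$6(|x_i|+|x_j|)\leq20+9m\leq\frac{89}4$, and so $x_ix_j\leq\frac{31}9$. Therefore
\[
-F_1\leq3\bigl(\tfrac53-m-\tfrac\nu9\bigr)^3+\tfrac{31}{12}\nu.
\]
The right side is convex on the triangle $0\leq\nu\leq9m\leq\frac94$. It equals
$\frac{125}9$ at the origin. At the two vertices with $m=\frac14$ it is less than
$10.6<\frac{125}9-\frac{13}4$. This proves the lemma.
\end{proof}

\subsection{A joint estimate for the remaining terms}

The term $Y$ couples $E$ with $S$ and $T$. To control it, we test the sectional
curvature on planes that depend on $S$ and $T$.

\begin{lemma}\label{lem:F2}
We have $F_2\geq-\frac94m\bigl(\frac53+9m+\frac56\eta\bigr)^2$.
\end{lemma}

\begin{proof}
Put $|S|^2=\sum_\alpha|S_\alpha|^2$, $|T|^2=\sum_i|T_i|^2$ and $N=|S|^2+|T|^2$.
For unit vectors $a\in A$ and $b\in B$, set
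\[
y=S_ba-\langle S_ba,a\rangle a,\quad z=T_ab-\langle T_ab,b\rangle b,\quad
a'=y\times a,\quad b'=z\times b.
\]
Then $a\times a'=y$ and $b\times b'=z$. For $t\in\mathbb R$, evaluate $R$ on the
two decomposable vectors $(a\pm b)\wedge(tb+a'\pm b')$ and take the mean:
\begin{equation}\label{eq:planes}
\begin{split}
0\leq{}&t^2K(a,a;b,b)+2t(|y|^2+|z|^2)+P(y,y)+Q(z,z)+3E(y,z)\\
&+K(a',a';b,b)+K(a,a;b',b')-2K(a,a';b,b').
\end{split}
\end{equation}

We average this over $a$ and $b$. For fixed $b$, write $X=S_b$. The second,
fourth and sixth moments of the two-sphere give
\begin{gather*}
\av_a\,yy^T=\tfrac17X^2+\tfrac2{105}|X|^2\Id,\qquad
\av_a\,a'a'^T=\tfrac2{15}|X|^2\Id-\tfrac15X^2,\\
\av_a\,y_ja_l=\tfrac15X_{jl},\qquad
\av_a\,a'_ja_ka_l=\tfrac1{15}(\varepsilon_{jpl}X_{pk}+\varepsilon_{jpk}X_{pl}).
\end{gather*}
Together with the corresponding formulas for $z$ and $b'$, these imply
\begin{gather*}
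\av K(a,a;b,b)=m,\qquad \av(|y|^2+|z|^2)=\tfrac1{15}N,\\
\av E(y,z)=\tfrac1{25}Y,\qquad \av K(a,a';b,b')=-\tfrac1{225}Z.
\end{gather*}
Since $\tr X^4=\frac12|X|^4$, the trace-free part of $X^2$ has norm
$|X|^2/\sqrt6$. Thus
\begin{equation}\label{eq:square}
\langle K_A,X^2\rangle\leq\bigl(3m+\eta/\sqrt6\bigr)|X|^2.
\end{equation}
Using also \eqref{eq:PQ} and the nonnegativity of $K$, we obtain
\begin{align*}
25\,\av P(y,y)&\leq\Bigl(\frac53\lambda+5m+\frac{25\eta}{21\sqrt6}\Bigr)|S|^2,\\
25\,\av K(a',a';b,b)&\leq\tfrac{10}3\,\av\bigl(|S_b|^2K_B(b,b)\bigr)
=2m|S|^2+\tfrac49(K_B)_{\alpha\beta}\langle S_\alpha,S_\beta\rangle\\
&\leq(2m-\lambda)|S|^2+Q_{\alpha\beta}\langle S_\alpha,S_\beta\rangle.
\end{align*}
The same bounds hold with $A$ and $B$ interchanged. Hence \eqref{eq:planes}
gives
\begin{equation}\label{eq:averaged}
0\leq25mt^2+\frac{10}3tN+\Bigl(\frac23\lambda+7m+\frac{25\eta}{21\sqrt6}\Bigr)N
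+F_2+\frac{20}9Z.
\end{equation}

It remains to bound $Z$. Let $U_{\beta l}$ and $U'_{\beta l}$ be the symmetric
parts of the matrices $\bigl((S_\beta)_{ij}\varepsilon_{jkl}\bigr)_{i,k}$ and
$\bigl(\varepsilon_{\beta\gamma\delta}(T_l)_{\alpha\delta}\bigr)_{\alpha,\gamma}$.
Then $Z=\sum_{\beta,l}K(U_{\beta l},U'_{\beta l})$. Diagonalizing two symmetric
matrices $U,U'$ shows that
\[
2|K(U,U')|\leq\langle K_A,U^2\rangle+\langle K_B,U'^2\rangle.
\]
In an eigenbasis of $S_\beta$ one finds
$\sum_lU_{\beta l}^2=\frac14(3S_\beta^2+|S_\beta|^2\Id)$, and similarly for
$\sum_\beta U'^2_{\beta l}$. By \eqref{eq:square},
\[
2|Z|\leq\Bigl(\frac92m+\frac{3\eta}{4\sqrt6}\Bigr)N.
\]

Put $\Lambda=\frac53+9m+\frac56\eta$. Since $\frac23\lambda+12m=\frac53+9m$ and
$(\frac{25}{21}+\frac56)/\sqrt6<\frac56$, inequality \eqref{eq:averaged} yields
\begin{equation}\label{eq:t}
F_2\geq-25mt^2-\bigl(\tfrac{10}3t+\Lambda\bigr)N.
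\end{equation}
The choice $t=-\frac3{10}\Lambda$ completes the proof.
\end{proof}

\subsection{Proof of the block estimate}

\begin{proof}[Proof of Proposition~\ref{prop:near}]
Since $m\leq\frac14$, we have $9(\lambda+3m)^2>40$, $\lambda\geq\frac{11}2m$ and
$\frac53+9m\leq\frac{47}{12}$. Lemmas~\ref{lem:blocks}--\ref{lem:F2} therefore give
\[
\Pf(R)+\frac{125}9\geq
m\left(53+\frac{11}2\eta^2-\Bigl(\frac{47}8+\frac54\eta\Bigr)^2\right).
\]
The expression in parentheses is positive by Cauchy--Schwarz, because
\[
\frac1{53}\Bigl(\frac{47}8\Bigr)^2+\frac2{11}\Bigl(\frac54\Bigr)^2<0.94.
\]
This proves the inequality, and equality requires $m=0$.

If $m=0$, then $K=0$ and $P=Q=\frac52\Id$. Letting $t\to-\infty$ in \eqref{eq:t}
shows that $S=T=0$. Thus $\Pf(R)=-3x_1x_2x_3$. By \eqref{eq:second-variation},
this equals $-\frac{125}9$ exactly when $x_1=x_2=x_3=\frac53$. These are the
blocks of $R_*$.
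\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Reduction to Einstein tensors}

The reduction is a symmetric version of operator scaling \cite{Gurvits}.

\begin{proof}[Proof of Theorem~\ref{thm:algebraic}]
Propositions~\ref{prop:far} and \ref{prop:near} prove the theorem when
$\Ric=5g$. In general, by continuity, we may assume $\sec>0$. The function
$L\mapsto\scal(L^*R)$ on positive definite matrices of determinant one is
bounded below by a positive multiple of $\sum_{i<j}l_i^2l_j^2$, where the $l_i$
are the eigenvalues of $L$. It therefore attains a minimum. At a minimum the
first variation shows that $R'=L^*R$ is Einstein, with some constant $\rho>0$.
Hence
\[
\Pf(R)=\Pf(R')\geq-\tfrac19\rho^3.
\]

Let $e_i$ be an orthonormal eigenbasis of $L$, and $w_j$ one of $L^*\Ric_R$. The
matrix $c_{ji}=R'(w_j,e_i,w_j,e_i)/\rho$ is doubly stochastic, and the
eigenvalues of $L^*\Ric_R$ are $\rho\sum_ic_{ji}l_i^{-2}$. The weighted
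arithmetic-geometric mean inequality gives
\[
\det\Ric_R\geq\rho^6\prod_il_i^{-2}=\rho^6.\qedhere
\]
\end{proof}

\subsection{The Euler characteristic}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $M$ is connected and, after passing to a double cover,
oriented. If the Einstein constant is zero, then $g$ is flat and $\chi(M)=0$.
Otherwise rescale so that $\Ric=5g$. Bishop's theorem gives
$\operatorname{vol}(M)\leq\frac{16}{15}\pi^3$. By \eqref{eq:GB} and
Theorem~\ref{thm:algebraic},
\[
\chi(M)\geq-\frac1{8\pi^3}\cdot\frac{125}9\cdot\frac{16\pi^3}{15}
=-\frac{50}{27}>-2.
\]
The intersection form on $H^3(M;\mathbb R)$ is skew-symmetric and nondegenerate,
so $b_3$ is even. By Poincar\'e duality $\chi(M)$ is even, and therefore
$\chi(M)\geq0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:two-connected}]
By Smale \cite{Smale}, a closed two-connected six-manifold is diffeomorphic to
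the connected sum of $S^6$ with $k\geq0$ copies of $S^3\times S^3$. Its Euler
characteristic is $2-2k$, so Theorem~\ref{thm:main} forces $k\leq1$. The standard
metrics give the converse.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pinched}]
In (1) we have $\sqrt{\det\Ric}\leq(\frac{41}8)^3<135$. The proof of
Theorem~\ref{thm:main} then still gives $\chi>-2$ on the oriented cover.

In (2), rescale so that $\rho=\pm5$. At each point
$\pm R=I+\frac45W$, where $W$ is a Weyl tensor and $I+W$ has $\sec\geq0$. Write
$\Pf(I+sW)=15+c_2s^2+c_3s^3$. Lemma~\ref{lem:representation} gives $c_2\geq0$,
and Theorem~\ref{thm:algebraic} gives $c_2+c_3\geq-\frac{260}9$. Hence
\[
\pm\Pf(R)\geq15-\frac{260}9\Bigl(\frac45\Bigr)^3>0,
\]
and \eqref{eq:GB} completes the proof.
\end{proof}

\end{document}
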